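\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage{hyperref}
\renewcommand{\labelenumi}{\textup{(\roman{enumi})}}

\newtheorem{theoremalpha}{Theorem}
\renewcommand{\thetheoremalpha}{\Alph{theoremalpha}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{notation}[theorem]{Notation}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\VV}{\mathbb{V}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\BGL}{\mathrm{BGL}}
\newcommand{\BGm}{\mathrm{B}\mathbb{G}_m}
\newcommand{\Bl}{\mathrm{Bl}}
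\newcommand{\R}{\mathrm{R}}
\newcommand{\sO}{\mathcal{O}}
\newcommand{\sF}{\mathcal{F}}
\newcommand{\sG}{\mathcal{G}}
\newcommand{\fF}{\mathfrak{F}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\red}{\mathrm{red}}
\newcommand{\ov}{\overline}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Coh}{Coh}

\begin{document}

\title{Nagata compactification of Artin stacks}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that every morphism of finite type between noetherian algebraic stacks with affine stabilizers and separated diagonals is an open immersion followed by a formally proper morphism. The second morphism satisfies finiteness of coherent cohomology, Grothendieck's existence theorem and proper base change. The given morphism need not be separated or tame, and the stacks need not be quotient stacks, even locally. We deduce that every smooth complex stack of this kind has a normal crossings compactification with pure cohomology and degenerate Hodge--de Rham spectral sequence. The theorem fails without affine stabilizers.
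\end{abstract}

\maketitle

\section*{Introduction}

Let $f\colon X\to S$ be a separated morphism of finite type between noetherian schemes. The study of $f$ usually starts from three classical facts.
\begin{enumerate}
\item The morphism $f$ is an open immersion followed by a proper morphism \cite{Nagata}.
\item Proper morphisms satisfy finiteness of coherent cohomology, Grothendieck's existence theorem and proper base change.
\item A smooth complex variety has a smooth compactification with normal crossings boundary. The compactification has pure cohomology and its Hodge--de Rham spectral sequence degenerates.
\end{enumerate}
For Artin stacks, (i) is of little use. An open substack of a proper stack is separated, and a separated stack with affine stabilizers has finite stabilizers. On the other hand, the theorems in (ii) hold for many non-separated stacks, such as $\BGL_n$ and $\Theta=[\A^1/\Gm]$. This led Halpern-Leistner and Preygel to take the existence theorem as the definition of properness for Artin stacks \cite{HLP}. In this paper we show that, with this notion, (i)--(iii) hold for Artin stacks with affine stabilizers, separated or not.

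As in \cite{LMB}, \emph{all algebraic stacks have quasi-compact and separated diagonal}. A noetherian stack $T$ is \emph{complete} along a coherent ideal $I$ if the functor $\Coh(T)\to\varprojlim_m\Coh(V(I^{m}))$ is an equivalence and
\[
\R\Gamma(T,\sF)\longrightarrow \R\varprojlim\nolimits_m\R\Gamma(T,\sF/I^m\sF)
\]
is an isomorphism for every coherent $\sF$. An example is the spectrum of an $I$-adically complete ring. We call a morphism of finite type $f\colon X\to S$ \emph{formally proper} if the following hold for every noetherian stack $T$ over $S$.
\begin{itemize}
\item[(F)] The functors $\R^q(f_T)_*$ preserve coherence.
\item[(E)] If $T$ is complete along $I$, then $X_T$ is complete along $I\sO_{X_T}$.
\end{itemize}
This is the notion of \cite[Def.~1.1.3]{HLP}, phrased without derived geometry as in \cite[\S\S2--3]{AHL}. We say that $f$ \emph{satisfies proper base change} if, for all noetherian stacks $T'\to T\to S$ and all integers $\ell$ invertible on $S$, the functor $\R(f_T)_*$ on bounded below complexes of \'etale $\Z/\ell$-modules commutes with pull-back to $T'$.

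\begin{theoremalpha}[Compactification]\label{T:A}
Let $f\colon X\to S$ be a morphism of finite type between noetherian algebraic stacks with affine stabilizers. Then there is a factorization
\[
X\xrightarrow{\ j\ }\ov X\xrightarrow{\ \ov f\ }S
\]
where $\ov X$ has affine stabilizers, $j$ is an open immersion onto the complement of an effective Cartier divisor and $\ov f$ is formally proper. Moreover:
\begin{enumerate}
\item The morphism $\ov f$ is universally closed and satisfies proper base change.
\item If $f$ has affine diagonal, then so has $\ov f$.
\end{enumerate}
\end{theoremalpha}

Since the base is a stack, the theorem also compactifies group actions (take $S=\mathrm{B}G$) and extends morphisms to compactifications (take for $S$ a compactification of the target).

\begin{theoremalpha}[Smooth compactification]\label{T:B}
Let $X$ be a smooth algebraic stack of finite type over $\C$ with affine stabilizers. Then $X$ is the complement of a simple normal crossings divisor $D$ in a smooth formally proper stack $\ov X$ with the following property. If $Y$ is $\ov X$ or an intersection of components of $D$, then $H^i(Y,\Q)$ is pure of weight $i$ for all $i$, and the spectral sequence
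\[
E_1^{p,q}=H^q(Y,\textstyle\bigwedge^p\mathbb{L}_Y)\Longrightarrow H^{p+q}_{\mathrm{dR}}(Y)
\]
has finite-dimensional terms and degenerates.
\end{theoremalpha}

The main new ingredient is a gluing theorem. For a closed substack $K\subseteq Y$, the extended Rees algebra defines a stack $B\to Y$ that contains both $Y$ and the blow-up $\Bl_KY$ as \emph{open} substacks, see Notation~\ref{N:B}.

\begin{theoremalpha}[Gluing along a blow-up]\label{T:C}
Let $Y\to S$ be of finite type with $S$ noetherian, let $K\subseteq Y$ be a closed substack and let $\Bl_KY\to M$ be an open immersion over $S$. If $K$ and $M$ are formally proper over $S$, then so is $B\cup_{\Bl_KY}M$. In particular, $Y$ is an open substack of a formally proper $S$-stack.
\end{theoremalpha}

Theorem~\ref{T:A} is then proved by noetherian induction. We compactify a closed substack $Z\subseteq X$ whose complement is a quotient stack, and attach its compactification $\ov Z$ to $X$ by a pushout. The resulting stack has a blow-up that is a quotient stack, and that is easy to compactify. We arrange that the center of the blow-up lies over $\ov Z$, and apply Theorem~\ref{T:C}.

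Compactifications by proper morphisms have been constructed for separated algebraic spaces by Conrad, Lieblich and Olsson \cite{CLO}, and for separated strictly tame Deligne--Mumford stacks by Rydh \cite{RyTame}. The latter is one of the applications for which \'etale d\'evissage was developed in \cite{RyDev}. For the quotient of a quasi-projective scheme by a linearized action of $\GL_n$, Theorem~\ref{T:A} follows by taking a projective closure. We know of no earlier general result for stacks with infinite stabilizers, and Theorem~\ref{T:A} seems to be new even for non-separated schemes. Our $\ov X$ is in general not separated, even if $X$ is. In particular, for a wild Deligne--Mumford stack we obtain a formally proper compactification, and we make no claim about proper ones.

The stack $B$ is the quotient of W{\l}odarczyk's full cobordant blow-up \cite{Wl}. The complement of $M$ in $B\cup M$ is $K\times\Theta$, which has the shape of an unstable stratum in geometric invariant theory. That such strata contribute only a finite amount of cohomology is an idea of Teleman \cite{Teleman} and Halpern-Leistner \cite{HL}, also used in \cite{KP}. Our pushouts rely on the work of Alper, Hall, Halpern-Leistner and Rydh \cite{AHHR} and on Rydh's noetherian approximation \cite{RyAbs}.

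We also need flatification and Chow's lemma for Artin stacks, and we claim no novelty for these. Flatification is due to Rydh in unpublished work, see the introduction of \cite{RyFlat}, and to our knowledge he has announced a Chow lemma as well. We give proofs of the versions that we need, using his smooth d\'evissage \cite{RySheaves}.

\subsection*{Outline}
Sections~\ref{S:blowups} and~\ref{S:chow} contain flatification and Chow's lemma. In Section~\ref{S:gluing} we describe the gluing and the class of \emph{$\Theta$-projective} stacks that it generates. In Section~\ref{S:existence} we embed $X$ in a $\Theta$-projective stack. Theorem~\ref{T:C} is proved in Section~\ref{S:formal}, and the proofs of Theorems~\ref{T:A} and~\ref{T:B} are completed in Section~\ref{S:etale}. In Section~\ref{S:example} we show that the assumption on stabilizers cannot be dropped. Appendix~\ref{A:complete} has two lemmas on formal sheaves.

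\subsection*{Conventions}
Stacks are noetherian, except in the proofs of Lemma~\ref{L:frame} and Proposition~\ref{P:partial}. We freely use that a quasi-coherent sheaf is the union of its coherent subsheaves \cite[Prop.~15.4]{LMB}. A morphism is \emph{projective} (resp.\ \emph{quasi-projective}) if it is a closed immersion (resp.\ an immersion) into $\PP(\sF)$ for a coherent $\sF$. We write $\VV(\sF)=\Spec\Sym\sF$.

If $U\subseteq X$ is open, a \emph{$U$-admissible blow-up} is the blow-up of an ideal that is trivial on $U$. We always tacitly multiply this ideal by an ideal defining $X\setminus U$. After the blow-up, $U$ is then the complement of an effective Cartier divisor. Admissible blow-ups are stable under composition \cite[Lem.~5.1.4]{RG}. \emph{Torsion} means sections that vanish over $U$, and a \emph{strict transform} is the schematic closure of the part over $U$.

\section{Smooth d\'evissage for blow-ups}\label{S:blowups}

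In this section we show that an admissible blow-up of a presentation of $X$ is smooth-locally dominated by an admissible blow-up of $X$. We fix an open substack $U\subseteq X$ and begin with the \'etale case.

\begin{lemma}\label{L:etale}
Let $Q\to X$ be representable, \'etale and of finite type, and let $\fc\subseteq\sO_Q$ be an ideal that is trivial over $U$. Then $\fc$ becomes invertible after a $U$-admissible blow-up of $X$.
\end{lemma}

\begin{proof}
We may assume that $X\setminus U$ is the support of a Cartier divisor. By \cite[Prop.~4.4]{RyDev} there is an open filtration $\emptyset=X_0\subseteq\dots\subseteq X_n=X$ such that $Q$ is finite \'etale of constant rank over every $X_i\setminus X_{i-1}$. This filtration can be pulled back to any blow-up. Admissible blow-ups of $X_i$ extend to $X$, and invertible ideals remain invertible after blowing up. By induction on $i$ we may thus assume that $\fc$ is invertible over the complement of a closed subset $Z$ over which $Q$ is finite of rank $d$.

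Let $\fc^{-1}=\mathcal{H}om(\fc,\sO_Q)$, viewed as a fractional ideal, and let $\fb=\fc\cdot\fc^{-1}\subseteq\sO_Q$. This ideal is trivial over $U$ and over $X\setminus Z$. Smooth-locally around a point of $Z$ there are sections $\sigma_1,\dots,\sigma_d$ of $Q$ that are disjoint over $Z$ and cover $Q|_Z$. Their germs at a geometric point of $Z$ are unique up to order. The ideals $\prod_k\sigma_k^{-1}\fb$ are trivial outside $Z$, so they glue to an ideal $\fa\subseteq\sO_X$, trivial on $U$.

On the blow-up of $\fa$ every factor $\sigma_k^{-1}\fb$ becomes invertible. The $\sigma_k$ are open immersions whose images cover $V(\fb)$. Hence $\fb$ becomes invertible, and so does its factor $\fc$.
\end{proof}

\begin{proposition}\label{P:cofinal}
Let $W\to X$ be a smooth presentation of finite type and let $J\subseteq\sO_W$ be an ideal that is trivial over $U$. Then there are a $U$-admissible blow-up $X'\to X$ and an open $W'\subseteq W\times_XX'$, surjective over $X'$, such that $J\sO_{W'}$ is invertible.
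\end{proposition}

\begin{proof}
Factor the presentation through $Q=\pi_0(W/X)$ \cite[6.8]{LMB}. The morphism $Q\to X$ is representable, \'etale and surjective, and $W\to Q$ is smooth and surjective with geometrically connected fibers. For such a morphism there is a smallest ideal $\fc\subseteq\sO_Q$ with $J\subseteq\fc\sO_W$, and its formation commutes with arbitrary base change \cite[Thm.~6.3]{RySheaves}. By Lemma~\ref{L:etale} we may blow up $X$ and assume that $\fc$ is invertible.

Write $J=\fc J_1$ and put $W'=W\setminus V(J_1)$. We have to show that $V(J_1)$ contains no fiber of $W\to Q$. Let $(A,\mathfrak m)$ be a local ring of a smooth chart of $Q$, and suppose that the closed fiber of $W_A$ lies in $V(J_1)$. This fiber is reduced, so $J\sO_{W_A}\subseteq\fc\mathfrak m\sO_{W_A}$. By minimality $\fc A\subseteq\fc\mathfrak m$, which is absurd.
\end{proof}

\begin{corollary}[Flatification]\label{C:flat}
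Let $Y\to X$ be representable, of finite type and flat over $U$. Then the strict transform of $Y$ is flat after a $U$-admissible blow-up of $X$. If $Y\to X$ is separated and an isomorphism over $U$, this strict transform is an open immersion.
\end{corollary}

\begin{proof}
Let $W\to X$ be a smooth presentation with $W$ affine. By \cite[Thm.~5.7.9]{RG}, the strict transform of $Y\times_XW$ is flat over some admissible blow-up $\Bl_JW$. Take $X'$ and $W'$ as in Proposition~\ref{P:cofinal}, and pull back along $W'\to\Bl_JW$. We obtain a closed subspace of $Y\times_XW'$ that is flat over $W'$ and is everything over $U$. By flatness it is the closure of its part over $U$. So the strict transform over $X'$ is flat. Finally, a flat separated representable morphism of finite type that is an isomorphism over a schematically dense open is an open immersion, cf.\ \cite[Cor.~5.7.11]{RG}.
\end{proof}

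\begin{corollary}\label{C:relchow}
Let $Y\to X$ be representable, separated and of finite type, and let $V\subseteq Y$ be an open substack that is quasi-projective over $X$. Then some $V$-admissible blow-up of $Y$ is quasi-projective over $X$.
\end{corollary}

\begin{proof}
Choose an open immersion $V\to P$ with $P$ projective over $X$, and let $\Gamma$ be the closure of $V$ in $Y\times_XP$. Both projections of $\Gamma$ are isomorphisms over $V$. By Corollary~\ref{C:flat}, after a $V$-admissible blow-up of $Y$ the projective morphism $\Gamma\to Y$ is a dense open immersion, hence an isomorphism. This gives a separated morphism $Y\to P$ that is an isomorphism over $V$. By the same corollary, a $V$-admissible blow-up of $Y$ is open in a blow-up of $P$.
\end{proof}

\section{Chow's lemma}\label{S:chow}

A stack is \emph{basic} if it has a quasi-affine morphism to $\BGL_{n,\Z}$ for some $n$. A basic stack has affine diagonal, and every coherent sheaf on it is a quotient of a vector bundle \cite{Totaro,Gross}. A stack with affine stabilizers has a stratification by basic stacks \cite[Prop.~8.2]{HR}. If it is reduced and non-empty, it therefore has a non-empty basic open substack.

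\begin{lemma}\label{L:frame}
Let $Y$ be an algebraic stack, let $A=\Gamma(Y,\sO_Y)$ and let $f_1,\dots,f_r$, $h_1,\dots,h_t$ be elements of $A[x_1,\dots,x_N]$. Suppose that the substack
\[
W=V(f_1,\dots,f_r)\setminus V(h_1,\dots,h_t)\subseteq\A^N_Y
\]
is a quasi-affine scheme and is smooth and surjective over $Y$. Then $Y$ is a quasi-affine scheme.
\end{lemma}

\begin{proof}
Let $T=\Spec A$. Let $w\in W$ be a point at which the relative dimension over $Y$ is $N-c$. After renumbering, $h_1$ and some $c\times c$ Jacobian minor $\delta$ of $f_1,\dots,f_c$ are non-zero at $w$. The scheme
\[
T'=\Spec A[x_1,\dots,x_N]_{\delta h_1}/(f_1,\dots,f_c)
\]
is smooth over $T$ of relative dimension $N-c$. Let $W_0$ be the connected component of $W\cap\{\delta h_1\neq0\}$ that contains $w$. It is closed in $Y\times_TT'$. It is also open, since both are smooth over $Y$ of the same relative dimension.

By flat base change, $\Gamma(Y\times_TT',\sO)=\Gamma(T',\sO)$. Hence $W_0=Y\times_TT''$ for an open and closed $T''\subseteq T'$, and $T''=\Spec\Gamma(W_0,\sO)$. As $W_0$ is quasi-affine, $W_0\to T''$ is an open immersion. By descent, $Y\to T$ is an open immersion over the image of $T''$. This image is an open neighborhood of the image of $w$, and $w$ was arbitrary. So $Y\to T$ is an open immersion.
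\end{proof}

\begin{theorem}\label{T:chow}
Let $U\subseteq X$ be a basic open substack. Then some $U$-admissible blow-up of $X$ is basic.
\end{theorem}

\begin{proof}
We may assume that $X\setminus U$ supports a Cartier divisor, so that $j\colon U\to X$ is affine. We first note the following.
\begin{itemize}
\item[$(*)$] After a $U$-admissible blow-up, a given coherent sheaf $\sF$ becomes, modulo torsion, a quotient of a vector bundle.
\end{itemize}
Indeed, choose a surjection $\sG_U\to\sF|_U$ with $\sG_U$ locally free of rank $r$. The sheaf $j_*\sG_U\times_{j_*j^*\sF}\sF$ surjects onto $\sF$. It thus has a coherent subsheaf $\sG$ that extends $\sG_U$ and surjects onto $\sF$. On the blow-up of its $r$th Fitting ideal, $\sG$ modulo torsion is locally free \cite[5.4.3]{RG}.

Let $p\colon W\to X$ be a smooth presentation with $W$ affine. It is separated, because the diagonal of $X$ is. It is quasi-affine over $U$, because $U$ has affine diagonal. By Corollary~\ref{C:relchow}, a $p^{-1}(U)$-admissible blow-up $\Bl_JW$ is quasi-projective over $X$. For $X'$ and $W'$ as in Proposition~\ref{P:cofinal}, the morphism $W'\to\Bl_JW\times_XX'$ is an immersion. So the scheme $W'$ is quasi-projective over $X'$. Replace $X$ by $X'$, and replace $W$ by the disjoint union of a finite affine cover of $W'$ that trivializes a relatively ample line bundle. Now $W$ is affine and $p$ is quasi-affine.

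Choose a coherent $\sF\subseteq p_*\sO_W$ such that $W\to\VV(\sF)$ is an immersion. After any $U$-admissible blow-up, this immersion factors through $\VV(\sF/\text{torsion})$, because $W$ is flat over $X$. By $(*)$ there are thus a $U$-admissible blow-up $X_1\to X$, a vector bundle $\sG_0$ on $X_1$ and ideals $\fa_1,\fa_2\subseteq\Sym\sG_0$ such that
\[
W\times_XX_1=V(\fa_1)\setminus V(\fa_2)\subseteq\VV(\sG_0).
\]
Each $\fa_i$ is generated by a coherent subsheaf, and the pull-backs of $\Sym\sG_0$ have no torsion. Using $(*)$ again, we find a $U$-admissible blow-up $X_2\to X_1$ on which $\fa_i$ is generated by the image of a vector bundle $\sG_i$, for $i=1,2$.

Let $\mathcal L$ be a line bundle that is ample for $X_2\to X$. Let $Y\to X_2$ be the product of the frame bundles of $\sG_0$, $\sG_1$, $\sG_2$ and $\mathcal L$. The scheme $W\times_XY$ is quasi-affine, since the pull-back of $\mathcal L$ is both ample and trivial on it. By Lemma~\ref{L:frame}, $Y$ is a quasi-affine scheme. So $X_2$ is quasi-affine over $\prod\BGL_{n_i}$, which is affine over $\BGL_{\sum n_i}$.
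\end{proof}

\section{Gluing along a blow-up}\label{S:gluing}

\begin{notation}\label{N:B}
Let $Y$ be of finite type over $S$ and let $K\subseteq Y$ be a closed substack with ideal $J$. Put $J^n=\sO_Y$ for $n\le0$, give the variable $s$ degree $-1$, and let
\[
\mathcal R=\bigoplus_{n\in\Z}J^ns^{-n}\subseteq\sO_Y[s^{\pm1}],\qquad
\pi\colon B=[\Spec_Y\mathcal R/\Gm]\longrightarrow Y .
\]
The open substack $\{s\ne0\}$ is isomorphic to $Y$. The \emph{vertex} $V\subseteq B$ is the closed substack defined by $\mathcal R_1$. Since $\mathcal R/(\mathcal R_1)=\sO_K[s]$, we have $V=K\times\Theta$. The complement of the vertex is
\[
\rho\colon B^\circ=\Proj\mathcal R_{\ge0}=\Bl_KY\longrightarrow Y .
\]
Both $\pi$ and $\rho$ are isomorphisms over $Y\setminus K$.

Given an open immersion $B^\circ\to M$ of $S$-stacks of finite type, we glue and write
\[
Y\star_KM=B\cup_{B^\circ}M .
\]
This stack contains $Y$ and $M$ as open substacks, and the complement of $M$ is $V$. Its diagonal is separated \cite[Thm.~C]{RyDev}.
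\end{notation}

\begin{definition}\label{D:theta}
The class of \emph{$\Theta$-projective} $S$-stacks is the smallest class of $S$-stacks of finite type with the following properties.
\begin{itemize}
\item[(P1)] It contains $S\times\BGL_n$ for every $n\ge0$.
\item[(P2)] If it contains $X$ and $X'\to X$ is projective, then it contains $X'$.
\item[(P3)] If it contains a closed substack of $X$ defined by a nilpotent ideal, then it contains $X$.
\item[(P4)] If it contains $K$ and $M$, then it contains $Y\star_KM$.
\end{itemize}
\end{definition}

Note that (P4) puts no further condition on $Y$. The class is stable under flat base change.

\begin{lemma}\label{L:basicprops}
A $\Theta$-projective $S$-stack is universally closed over $S$, and it has affine stabilizers if $S$ has. If $Y$ and $M$ have affine diagonal over $S$ and $B^\circ\to M$ is affine, then $Y\star_KM$ has affine diagonal over $S$.
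\end{lemma}

\begin{proof}
For the first two claims only (P4) needs an argument. The stack $\Theta$ is universally closed over $\Z$, and $M\amalg(K\times\Theta)\to Y\star_KM$ is surjective and preserves stabilizers. Both claims follow. For the last claim, $B$ has affine diagonal over $S$, so it suffices to show that $B^\circ\to B\times_SM$ is affine. It is the composition of the affine morphisms $B^\circ\to B\times_SB^\circ$ and $B\times_SB^\circ\to B\times_SM$.
\end{proof}

\begin{example}
Let $S=Y$. Then $B=Y\star_K\Bl_KY$ is $\Theta$-projective, and hence so is $Y\star_KB$. The latter contains two copies of $Y$ glued along $Y\setminus K$. This compactifies, for instance, the plane with a double origin over $\A^2$.
\end{example}

\section{Construction of the compactification}\label{S:existence}

We first attach a compactification of a closed substack.

\begin{proposition}\label{P:partial}
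Let $X$ and $\ov Z$ be of finite type over $S$. Let $Z\to X$ be a closed immersion and $Z\to\ov Z$ an affine open immersion, both over $S$. Then there is an $S$-stack $X^+$ of finite type that contains $X$ as an open substack and $\ov Z$ as a closed substack, with $X\cap\ov Z=Z$. If $X$ and $\ov Z$ have affine diagonal over $S$, we can arrange that $X^+$ has too.
\end{proposition}

\begin{proof}
By \cite[Thm.~1.8]{AHHR}, the pushout of a closed immersion and an affine morphism exists among quasi-separated algebraic stacks and is a geometric pushout. Let $P=X\amalg_Z\ov Z$. It is quasi-compact, though usually not noetherian. Being geometric means that on a smooth affine chart $\Spec A\to P$ the stacks $X$, $\ov Z$ and $Z$ are spectra of rings $A_1$, $A_2$ and $A_0$ with $A=A_1\times_{A_0}A_2$.

In particular, $\ov Z\to P$ is a closed immersion and $X\to P$ is an isomorphism outside $\ov Z$. If $a\in A$ lifts an element of $A_2$ whose non-vanishing locus lies in $\Spec A_0$, then $A_a=(A_1)_a$. It follows that $X\to P$ is an open immersion.

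Let $W\to P$ be a smooth presentation with $W$ affine. By flatness, the algebraic space $W\times_PW$ is the Ferrand pushout of its restrictions to $X$ and $\ov Z$. A Ferrand pushout of separated (resp.\ affine) algebraic spaces is separated (resp.\ affine) \cite[Thm.~6.1.1]{TT}. Hence $P$ has separated diagonal. Working smooth-locally on $S$, we also see that $P\to S$ has affine diagonal if $X$ and $\ov Z$ have.

By \cite[Cor.~C]{RyAbs}, a morphism of quasi-compact and quasi-separated stacks is an inverse limit of finitely presented morphisms with affine transition maps. Write $P=\varprojlim P_\lambda$ over $S$, and replace each $P_\lambda$ by the schematic image of $P$. For large $\lambda$, the diagonal of $P_\lambda\to S$ is separated, and it is affine if that of $P\to S$ is \cite[Thm.~C]{RyApprox}. Also, $X$ is then the preimage of an open substack $X_\lambda\subseteq P_\lambda$.

The morphisms $\ov Z\to P_\lambda$ and $X\to X_\lambda$ are affine and of finite type, and they are closed immersions in the limit. So they are closed immersions for large $\lambda$. The second one is schematically dominant, hence an isomorphism. Take $X^+=P_\lambda$.
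\end{proof}

The next lemma removes the components of a center that lie in the boundary.

\begin{lemma}\label{L:center}
Let $X\subseteq X^+$ be open and let $C\subseteq X^+$ be closed. Let $J\subseteq\sO_{X^+}$ be an ideal with $|V(J)|\cap|X|\subseteq|C|$. Then there are an $X$-admissible blow-up $Y\to X^+$ and a factorization $J\sO_Y=L\cdot J'$ such that $L$ is an invertible ideal and $|V(J')|$ maps into $|C|$.
\end{lemma}

\begin{proof}
We may assume that $X^+\setminus X$ is defined by an invertible ideal $D$. Let $I$ be the ideal of $C$. Then $(ID)^m\subseteq J$ for some $m$. Let $Y$ be the blow-up of $J+D^m$, and let $L=(J+D^m)\sO_Y$. On $Y$ we have $J=LJ'$ and $D^m=LD'$ with $J'+D'=\sO_Y$. Near a point of $V(J')$ the ideal $D'$ is trivial, so $I^mD^m\subseteq J=D^mJ'$. Thus $I^m\subseteq J'$ near that point.
\end{proof}

\begin{theorem}\label{T:existence}
Let $X\to S$ be as in Theorem~\ref{T:A}. Then $X$ is the complement of an effective Cartier divisor in a $\Theta$-projective $S$-stack $\ov X$. If $X\to S$ has affine diagonal, we can arrange that $\ov X\to S$ has too.
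\end{theorem}

\begin{proof}
It suffices to find an open immersion into a $\Theta$-projective stack, since we can then blow up the complement.

Suppose that the theorem holds for $Z=X_\red$. Let $X^+$ be given by Proposition~\ref{P:partial}, and let $\ov X$ be the closure of $X$ in $X^+$. Then $\ov X_\red$ is a closed substack of $\ov Z$, so $\ov X$ is $\Theta$-projective by (P2) and (P3). We may therefore assume that $X$ is reduced and non-empty. By noetherian induction, we may also assume that the theorem holds for all smaller reduced closed substacks.

Choose a non-empty basic open $U\subseteq X$. The reduced closure of its image in $S$ has a non-empty basic open substack $S_1$. After shrinking $U$, we may assume that it maps to $S_1$. As $S_1$ has affine diagonal, every quasi-affine morphism $U\to\BGL_n$ then induces a quasi-affine morphism $U\to S\times\BGL_n$.

Let $Z=(X\setminus U)_\red$. Let $\ov Z$ be given by the inductive hypothesis and $X^+$ by Proposition~\ref{P:partial}. By Theorem~\ref{T:chow}, there are a $U$-admissible blow-up $X_1\to X^+$ and a quasi-affine morphism $X_1\to\BGL_n$. The morphism $X_1\to S\times\BGL_n$ is representable, separated and of finite type, and its restriction to $U$ is quasi-affine. By Corollary~\ref{C:relchow} we obtain a $U$-admissible blow-up $\Bl_JX^+$ that is quasi-projective over $S\times\BGL_n$.

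We have $|V(J)|\cap|X|\subseteq|\ov Z|$. Apply Lemma~\ref{L:center} with $C=\ov Z$ to get $Y\to X^+$ and $J'$, and put $K=V(J')$. Then:
\begin{enumerate}
\item $X$ is an open substack of $Y$.
\item $K_\red$ is projective over $\ov Z$. Hence $K$ is $\Theta$-projective by (P2) and (P3).
\item $\Bl_KY=\Bl_{J\sO_Y}Y$ is projective over $\Bl_JX^+$. Hence it is the complement of a Cartier divisor in a stack $M$ that is projective over $S\times\BGL_n$.
\end{enumerate}
Thus $\ov X=Y\star_KM$ is $\Theta$-projective and contains $X$ as an open substack. The claim about diagonals follows from Proposition~\ref{P:partial} and Lemma~\ref{L:basicprops}.
\end{proof}

\section{Formal properness}\label{S:formal}

Given an ideal $I$, a \emph{formal sheaf} is an object $\fF=(\sF^{(m)})_{m\geq 0}$ of the abelian category $\varprojlim\Coh(V(I^{m+1}))$. It is \emph{algebraizable} if it is the completion $\widehat\sF$ of a coherent sheaf $\sF$.

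\begin{proof}[Proof of Theorem~\ref{T:C}]
Let $X=Y\star_KM$. Base change everything along $T\to S$ and keep the notation. The algebra $\mathcal R$ need no longer be a Rees algebra, but the following facts survive. We have $\mathcal R_{\le0}=\sO_Y[s]$, and $\mathcal R_{\ge0}$ is generated by the coherent sheaf $\mathcal R_1$. The vertex is $K\times\Theta$ and $B^\circ=\Proj\mathcal R_{\ge0}$. Finally, $\pi$ and $\rho$ are isomorphisms outside $K$.

A coherent sheaf on $B$ is a finitely generated graded $\mathcal R$-module $N$, and $\R\pi_*N=N_0$ is coherent. The module $N_{\ge0}$ is finitely generated over $\mathcal R_{\ge0}$. So by Serre's theorem \cite[III, 2.2.1, 2.3.1]{EGA},
\begin{equation}\label{E:serre}
N_n\longrightarrow\R\rho_*\bigl(N(n)|_{B^\circ}\bigr)\quad\text{is an isomorphism for }n\gg0 .
\end{equation}

\emph{Finiteness.} Let $f$, $f_M$ and $f_Y$ be the morphisms from $X$, $M$ and $Y$ to $T$. Let $\sF$ be coherent on $X$, and let $\mathcal C$ be the homotopy fiber of $\R\pi_*(\sF|_B)\to\R\rho_*(\sF|_{B^\circ})$. The open cover $X=B\cup M$ gives a distinguished triangle
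\begin{equation}\label{E:triangle}
\R(f_Y)_*\mathcal C\longrightarrow\R f_*\sF\longrightarrow\R(f_M)_*(\sF|_M).
\end{equation}
The complex $\mathcal C$ is bounded, has coherent cohomology and vanishes outside $K$. Its cohomology sheaves thus have finite filtrations by coherent $\sO_K$-modules. As $K$ and $M$ satisfy (F), both outer terms have coherent cohomology. So $X$ satisfies (F).

\emph{Existence.} Let $T$ be complete along $I$. By Lemma~\ref{L:ff}, we only have to show that every formal sheaf on $X$ is algebraizable, and algebraizable sheaves are stable under kernels, cokernels and extensions. We proceed in three steps.

First, formal sheaves on $V=K\times\Theta$ are algebraizable. Indeed, $K\times[\PP^1/\Gm]$ is projective over $K\times\BGL_1$, hence complete by Lemma~\ref{L:BGL}. The divisor $\{0\}$ defines a retraction $[\PP^1/\Gm]\to\Theta$ of the inclusion. So every formal sheaf on $V$ extends to $K\times[\PP^1/\Gm]$.

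Second, let $\mathfrak Q$ be a formal sheaf on $X$ that vanishes on $M$. On $B$ it is given by graded modules $Q^{(m)}$. Choose $a,b>0$ such that $Q^{(0)}$ is generated in degrees $\ge-a$ and, using \eqref{E:serre}, vanishes in degrees $\ge b$. By Nakayama's lemma the same holds for every $Q^{(m)}$. Hence $\mathcal R_{a+b}$ annihilates all the $Q^{(m)}$. In other words, a fixed power of the ideal of $V$ annihilates $\mathfrak Q$. So $\mathfrak Q$ has a finite filtration by formal sheaves on $V$ and is algebraizable.

Third, let $\fF$ be any formal sheaf on $X$, given on $B$ by graded modules $L^{(m)}$. As $M$ is complete, $\fF|_M=\widehat{\sG}_M$ for a coherent sheaf $\sG_M$ on $M$. Extend $\sG_M|_{B^\circ}$ to a coherent sheaf $N$ on $B$. The sum $\bigoplus_mI^mL^{(m)}$ is a coherent sheaf on the base change of $B$ to $\Spec_T\bigoplus I^m/I^{m+1}$. Applying \eqref{E:serre} to it, and then using induction on $m$, we find an $n_0$ such that
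\[
L^{(m)}_n\cong\R\rho_*\bigl(L^{(m)}(n)|_{B^\circ}\bigr)\qquad\text{for all $n\ge n_0$ and all $m$.}
\]
The maps $N|_{B^\circ}\to L^{(m)}|_{B^\circ}$ therefore induce compatible $\mathcal R_{\ge0}$-linear maps $N_{\ge n_0}\to L^{(m)}$. These give compatible $\mathcal R$-linear maps
\[
N'=\mathcal R\otimes_{\mathcal R_{\ge0}}N_{\ge n_0}\longrightarrow L^{(m)} .
\]
The coherent sheaf $N'$ agrees with $N$ on $B^\circ$, so it glues with $\sG_M$ to a coherent sheaf $\sG$ on $X$. We have constructed a map $\widehat\sG\to\fF$ that is an isomorphism on $M$. Its kernel and cokernel are algebraizable by the second step. Hence so is $\fF$.
\end{proof}

\begin{corollary}\label{C:formal}
A $\Theta$-projective $S$-stack is formally proper over $S$.
\end{corollary}

\begin{proof}
Formal properness is stable under composition and base change. So (P1) and (P2) follow from Lemma~\ref{L:BGL}, and (P4) is Theorem~\ref{T:C}. For (P3), filter a coherent or formal sheaf by the powers of the nilpotent ideal and use Lemma~\ref{L:ff}.
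\end{proof}

\section{\'Etale cohomology and weights}\label{S:etale}

We use the standard approximation of $\BGL_n$. The Grassmannian $\mathrm{Gr}$ of rank $n$ quotients of $\Z^m$ is open in a vector bundle over $\BGL_n$, and the complement has codimension $m-n+1$ in every fiber. By homotopy invariance and relative purity, pull-back along $\mathrm{Gr}\to\BGL_n$, or along any base change of it, is an isomorphism on cohomology in a range of degrees that grows with $m$. Since $\mathrm{Gr}$ is projective, $S\times\BGL_n\to S$ satisfies proper base change.

\begin{lemma}\label{L:pi}
The morphism $\pi\colon B\to Y$ satisfies proper base change.
\end{lemma}

\begin{proof}
Let $s$ be the coordinate of $\PP^1$ and let $\ov B=[\Bl_{K\times\{0\}}(Y\times\PP^1)/\Gm]$. It is projective over $Y\times\BGm$, so $\ov B\to Y$ satisfies proper base change. The chart of $\Bl_{(J,s)}(Y\times\A^1)$ where $s$ generates the ideal is $\Spec\mathcal R$. This gives an open immersion $j\colon B\to\ov B$.

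The open subset where $J$ generates the ideal is the total space of a line bundle over $B^\circ$, and its quotient by $\Gm$ is $B^\circ\times\Theta$. The quotient of $Y\times(\PP^1\setminus0)$ is $Y\times\Theta$. These two open substacks cover $\ov B\setminus B$. Over each of them, $j$ has the form $N\to N\times\Theta$, with $N=B^\circ$ or $N=Y$.

For a sheaf $\sF$ on $N$, the pull-back of $\R j_*\sF$ to $N\times\{0\}$ has cohomology sheaves $\sF$ and $\sF(-1)$ in degrees $0$ and $1$, by relative purity. Thus $\R j_*$ commutes with base change on $N$, and in particular with base change on $Y$. The whole description is stable under base change on $Y$, so the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:A}]
By Theorem~\ref{T:existence}, Lemma~\ref{L:basicprops} and Corollary~\ref{C:formal}, it remains to prove that $\Theta$-projective stacks satisfy proper base change. We have seen (P1). The usual proper base change theorem gives (P2), and (P3) is clear. For (P4), consider the triangle \eqref{E:triangle} for a complex $\sF$ of \'etale sheaves. The formation of $\mathcal C$ commutes with base change, by Lemma~\ref{L:pi} and since $\rho$ is projective. Moreover $\mathcal C$ is supported on $K$. Both outer terms therefore commute with base change, by the hypothesis on $K$ and $M$.
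\end{proof}

Over $\C$, the cohomology of a stack of finite type, or of a pair of such stacks, has a functorial mixed Hodge structure. It is obtained by applying \cite{Deligne} to a smooth hypercovering by schemes.

\begin{proposition}\label{P:weights}
If $X$ is $\Theta$-projective over $\C$, then $H^i(X,\Q)$ has weights $\le i$ for all $i$.
\end{proposition}

\begin{proof}
We prove the stronger statement that $H^i(X',\Q)$ has weights $\le i$ whenever $X'$ is projective over $X\times\BGm^r$ for some $r$. For $X=\BGL_n$, the approximation above replaces $X'$ by a projective scheme, for which the bound is known \cite[Thm.~8.2.4]{Deligne}. The statement is clearly preserved by (P2) and (P3).

Let $X=Y\star_KM$. We may absorb the factor $\BGm^r$ into $Y$, $K$ and $M$, and so assume that $g\colon X'\to X$ is projective. A prime will denote the inverse image under $g$. By the long exact sequence of the pair $(X',M')$, it suffices to bound the weights of
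\[
H^i(X',M')=H^i(B',B^{\circ\prime}).
\]
Let $B_K$ and $B^\circ_K$ be the inverse images of $K\subseteq Y$. We claim that the restriction maps
\[
H^i(B',B^{\circ\prime})\to H^i(B_K',B_K^{\circ\prime})
\quad\text{and}\quad
H^i(B'_K)\to H^i\bigl((K\times\BGm)'\bigr)
\]
are isomorphisms. The integral cohomology groups are finitely generated, so we may check this with coefficients in $\Z/\ell$ for a prime $\ell$. Let $\sF=\R g_*(\Z/\ell)$.

With $\mathcal C$ as in \eqref{E:triangle}, Lemma~\ref{L:pi} identifies the first map with $H^i(Y,\mathcal C)\to H^i(K,\mathcal C|_K)$. This is an isomorphism because $\mathcal C$ is supported on $K$.

For the second map, note that $s\mathcal R_1=J$. So $B_K$ is the union of the two closed substacks $\{\mathcal R_1=0\}$ and $\{s=0\}$, and these meet in $K\times\BGm$. Each of them is the quotient of a cone over $K$ by its contracting $\Gm$-action. By Springer's contraction lemma \cite[Lem.~6]{Braden}, the cohomology of $\sF$ on such a quotient equals its cohomology on $K\times\BGm$. The claim follows by Mayer--Vietoris.

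Now $(K\times\BGm)'$ is projective over $K\times\BGm$, and $B_K^{\circ\prime}$ is projective over $K$. By the hypothesis on $K$, the outer terms of the exact sequence
\[
H^{i-1}(B_K^{\circ\prime})\to H^i(B_K',B_K^{\circ\prime})\to H^i(B'_K)
\]
have weights $\le i$. Hence so has the middle term.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:B}]
Spread out $X$, together with a stratification by basic stacks, to a stack $X_A$ with affine stabilizers over a finitely generated subring $A\subseteq\C$. Let $\ov X_A$ be given by Theorem~\ref{T:existence}. Then $\ov X_A\otimes_A\C$ is $\Theta$-projective over $\C$. It is reduced, since $X$ is schematically dense in it.

Resolution of singularities and principalization in characteristic zero are functorial for smooth morphisms, so they apply to stacks \cite{Temkin}. They give a projective morphism $\ov X\to\ov X_A\otimes_A\C$, an isomorphism over $X$, such that $\ov X$ is smooth and $D=\ov X\setminus X$ has simple normal crossings.

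Let $Y$ be as in the theorem. It is smooth and $\Theta$-projective, so $H^i(Y,\Q)$ has weights $\le i$ by Proposition~\ref{P:weights}. For the opposite bound, stratify $Y$ by smooth basic stacks. In any bounded range of degrees, the cohomology of a stratum is that of a smooth variety, by the approximation above. So its $H^i$ has weights $\ge i$, and the Gysin sequences give the same for $Y$.

Finally, after enlarging $A$, the stack $Y$ has a model $Y_A$ that is smooth over $A$ and projective over $\ov X_A$. By (F), every $H^q(Y_A,\bigwedge^p\mathbb L_{Y_A/A})$ is a finitely generated $A$-module. The main theorem of Kubrak and Prikhodko \cite{KP} states that the Hodge--de Rham spectral sequence degenerates for every smooth stack in characteristic zero that has such a model.
\end{proof}

\section{Non-affine stabilizers}\label{S:example}

The following example shows that Theorem~\ref{T:A} fails without the assumption on stabilizers, even for separated stacks and even if we only ask for (F).

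\begin{proposition}
Let $A=\C[[q]]$ and let $E$ be an elliptic curve over $\C((q))$ whose $j$-invariant is not in $A$. Then $X=\mathrm BE$ is not an open substack of an $A$-stack $\ov X$ of finite type on which all coherent cohomology groups are finitely generated over $A$.
\end{proposition}

\begin{proof}
Suppose that $\ov X$ exists. We may replace it by any $X$-admissible blow-up. Applying Corollary~\ref{C:flat} to the inertia stack, we may thus assume that the closure $N$ of $I_X$ in $I_{\ov X}$ is flat over $\ov X$. It is then a closed subgroup. Let $\ov X\to Y$ be the rigidification along $N$ \cite[Thm.~A.1]{AOV}. The stack $Y$ has separated diagonal, since $N$ is closed, and it contains $\Spec\C((q))$ as an open substack. By Theorem~\ref{T:chow} we may blow up further and assume that $Y$ has affine stabilizers.

Let $x$ be a point of the special fiber $\ov X_0$. It is the image of the closed point under a morphism $\Spec A'\to\ov X$, where $A'$ is a discrete valuation ring that dominates $A$ and whose generic point maps to $X$. The group $N_{A'}$ is smooth and separated, with generic fiber $E$. If its special fiber were not affine, then its identity component would have proper connected fibers. It would then be an elliptic curve over $A'$ \cite[IV, 15.7.10]{EGA}, which is impossible as $j(E)\notin A'$. So $\ov X_0$ has affine stabilizers.

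By \cite[Thm.~1.4.2]{DG}, quasi-coherent cohomology on $\ov X_0$ therefore vanishes above some degree $d$. Let $\sF$ be a coherent sheaf on $\ov X$ without $q$-torsion. For $i>d$, multiplication by $q$ is surjective on $H^i(\ov X,\sF)$, so this group is zero by Nakayama's lemma. The inclusion $\iota\colon X\to\ov X$ is affine, and $\iota_*\sO_X$ is a filtered union of such sheaves. Hence $H^i(X,\sO_X)=0$ for $i>d$. But $H^*(\mathrm BE,\sO)$ is a polynomial ring on a generator of degree two.
\end{proof}

\appendix

\section{Two lemmas on formal sheaves}\label{A:complete}

The results of this appendix are variants of results in \cite{HLP} and \cite{AHL}. We give the arguments in the form used above.

\begin{lemma}\label{L:ff}
Let $f\colon X\to T$ be of finite type and satisfy \textup{(F)}, and let $T$ be complete along $I$. Then $\R\Gamma(X,\sF)=\R\varprojlim\R\Gamma(X,\sF/I^m\sF)$ for every coherent $\sF$. Completion is fully faithful on $\Coh(X)$, and the algebraizable formal sheaves are stable under kernels, cokernels and extensions.
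\end{lemma}

\begin{proof}
The first claim says that $\R\varprojlim\R\Gamma(X,I^m\sF)=0$. Apply (F) to the base change along $\Spec_T\bigoplus I^m\to T$. It shows that $\bigoplus_m\R^qf_*(I^m\sF)$ is finitely generated over $\bigoplus I^m$. As in \cite[III, 4.1.7]{EGA}, the pro-systems $(\R^qf_*(I^m\sF))_m$ and $(I^m\R^qf_*\sF)_m$ are then isomorphic. The functor $\R\varprojlim\R\Gamma(T,-)$ kills the second one, because $T$ is complete. The first claim now follows from the Leray spectral sequence.

Applying the first claim to the cohomology sheaves of $\R\mathcal{H}om(\sF,\sG)$, we see that the exact completion functor preserves all Ext groups, cf.\ \cite[Prop.~3.5]{AHL}. This gives the remaining claims.
\end{proof}

\begin{lemma}\label{L:BGL}
Projective morphisms and the morphisms $\BGL_n\to\Spec\Z$ are formally proper.
\end{lemma}

\begin{proof}
Condition (F) is classical for projective morphisms. For $\BGL_n$ it says that $H^q(\GL_n,N)$ is finitely generated whenever $N$ is a finitely generated representation over a noetherian ring. This is a case of \cite[Thm.~10.5]{vdK}.

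Let $T$ be complete along $I$. By Lemma~\ref{L:ff} it remains to algebraize a formal sheaf $\fF$. Let first $g\colon X\to T$ be projective. For $k\gg0$, the direct image $\mathfrak G$ of $\fF(k)$ is a coherent formal sheaf and $(g^*\mathfrak G)(-k)\to\fF$ is surjective. This is local on $T$, see \cite[III, 3.4.2 and \S5.2]{EGA}. As $\mathfrak G$ is algebraizable, repeating the argument for the kernel presents $\fF$ as the cokernel of a map of algebraizable sheaves.

A formal sheaf on $T\times\BGL_n$ is a formal sheaf $(\sF^{(m)})$ on $T$ with compatible coactions of $\Z[\GL_n]$. By Nakayama's lemma, all the $\sF^{(m)}$ have the same finite set of weights for the diagonal torus. After twisting by a power of the determinant, we may assume that these weights lie in $\mathbb N^n$ and have total degree at most $d$.

We claim that the coactions take values in $\sF^{(m)}\otimes\Z[\mathrm M_n]$, where $\mathrm M_n$ is the scheme of matrices. Let $\psi/\det^k$ be the image of a local section, with $\psi$ polynomial and $k>0$. By the condition on the weights, its pull-back along
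\[
(g,u,h)\longmapsto g\cdot\mathrm{diag}(u,1,\dots,1)\cdot h
\]
is polynomial in $u$. So $\psi$ maps to zero under the homomorphism $\Z[\mathrm M_n]/(\det)\to\Z[\GL_n\times\GL_n]$ given by $u=0$. This is a homomorphism of flat $\Z$-algebras. It is injective over every field, because the determinant hypersurface is integral and the matrices of rank $n-1$ are dense in it. It therefore remains injective after tensoring with any abelian group. Thus $\det$ divides $\psi$, and the claim follows by induction on $k$.

Considering the action of the center, we see that all the coactions take values in $\sF^{(m)}\otimes C$, where $C$ is the finite free coalgebra of polynomials of degree at most $d$. Since $T$ is complete, the sheaves and their coactions algebraize to a coherent sheaf $\sF$ with a coaction $\sF\to\sF\otimes C$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AOV} D.~Abramovich, M.~Olsson and A.~Vistoli, \emph{Tame stacks in positive characteristic}, Ann. Inst. Fourier \textbf{58} (2008), 1057--1091.

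\bibitem{AHHR} J.~Alper, J.~Hall, D.~Halpern-Leistner and D.~Rydh, \emph{Artin algebraization for pairs with applications to the local structure of stacks and Ferrand pushouts}, Forum Math. Sigma \textbf{12} (2024); arXiv:2205.08623.

\bibitem{AHL} J.~Alper, J.~Hall and D.~B.~Lim, \emph{Coherently complete algebraic stacks in positive characteristic}, arXiv:2309.01388.

\bibitem{Braden} T.~Braden, \emph{Hyperbolic localization of intersection cohomology}, Transform. Groups \textbf{8} (2003), 209--216.

\bibitem{CLO} B.~Conrad, M.~Lieblich and M.~Olsson, \emph{Nagata compactification for algebraic spaces}, J. Inst. Math. Jussieu \textbf{11} (2012), 747--814.

\bibitem{Deligne} P.~Deligne, \emph{Th\'eorie de Hodge III}, Publ. Math. IH\'ES \textbf{44} (1974), 5--77.

\bibitem{DG} V.~Drinfeld and D.~Gaitsgory, \emph{On some finiteness questions for algebraic stacks}, Geom. Funct. Anal. \textbf{23} (2013), 149--294.

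\bibitem{Gross} P.~Gross, \emph{Tensor generators on schemes and stacks}, Algebr. Geom. \textbf{4} (2017), 501--522.

\bibitem{EGA} A.~Grothendieck, \emph{\'El\'ements de g\'eom\'etrie alg\'ebrique III, IV}, Publ. Math. IH\'ES (1961--1967).

\bibitem{HR} J.~Hall and D.~Rydh, \emph{Coherent Tannaka duality and algebraicity of Hom-stacks}, Algebra Number Theory \textbf{13} (2019), 1633--1675.

\bibitem{HL} D.~Halpern-Leistner, \emph{The derived category of a GIT quotient}, J. Amer. Math. Soc. \textbf{28} (2015), 871--912.

\bibitem{HLP} D.~Halpern-Leistner and A.~Preygel, \emph{Mapping stacks and categorical notions of properness}, Compos. Math. \textbf{159} (2023), 530--589.

\bibitem{vdK} W.~van der Kallen, \emph{Good Grosshans filtration in a family}, Autour des sch\'emas en groupes III, Panor. Synth\`eses \textbf{47}, Soc. Math. France, 2015.

\bibitem{KP} D.~Kubrak and A.~Prikhodko, \emph{Hodge-to-de Rham degeneration for stacks}, Int. Math. Res. Not. (2022); arXiv:1910.12665.

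\bibitem{LMB} G.~Laumon and L.~Moret-Bailly, \emph{Champs alg\'ebriques}, Springer, 2000.

\bibitem{Nagata} M.~Nagata, \emph{A generalization of the imbedding problem of an abstract variety in a complete variety}, J. Math. Kyoto Univ. \textbf{3} (1963), 89--102.

\bibitem{RG} M.~Raynaud and L.~Gruson, \emph{Crit\`eres de platitude et de projectivit\'e}, Invent. Math. \textbf{13} (1971), 1--89. References are to the first part.

\bibitem{RyDev} D.~Rydh, \emph{\'Etale d\'evissage, descent and pushouts of stacks}, J. Algebra \textbf{331} (2011), 194--223; arXiv:1005.2171.

\bibitem{RyTame} D.~Rydh, \emph{Compactification of tame Deligne--Mumford stacks}, draft, 2011.

\bibitem{RyApprox} D.~Rydh, \emph{Noetherian approximation of algebraic spaces and stacks}, J. Algebra \textbf{422} (2015), 105--147.

\bibitem{RySheaves} D.~Rydh, \emph{Approximation of sheaves on algebraic stacks}, Int. Math. Res. Not. (2016), 717--737.

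\bibitem{RyAbs} D.~Rydh, \emph{Absolute noetherian approximation of algebraic stacks}, arXiv:2311.09208.

\bibitem{RyFlat} D.~Rydh, \emph{Functorial flatification of proper morphisms}, preprint, 2024.

\bibitem{Teleman} C.~Teleman, \emph{The quantization conjecture revisited}, Ann. of Math. \textbf{152} (2000), 1--43.

\bibitem{Temkin} M.~Temkin, \emph{Functorial desingularization over $\Q$: boundaries and the embedded case}, Israel J. Math. \textbf{224} (2018), 455--504.

\bibitem{TT} M.~Temkin and I.~Tyomkin, \emph{Ferrand pushouts for algebraic spaces}, Eur. J. Math. \textbf{2} (2016), 960--983. Numbering as in arXiv:1305.6014.

\bibitem{Totaro} B.~Totaro, \emph{The resolution property for schemes and stacks}, J. Reine Angew. Math. \textbf{577} (2004), 1--22.

\bibitem{Wl} J.~W{\l}odarczyk, \emph{Functorial resolution by torus actions}, arXiv:2203.03090.

\end{thebibliography}

\end{document}
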